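\documentclass[oneside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Och}{\Omega^{\mathrm{ch}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Quantum periods and birational maps]{Quantum periods and birational maps.\\ Hochschild cohomology of minimal models.}
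\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hochschild cohomology is the tangent space to the moduli space of non-commutative deformations of a projective manifold. For a Calabi--Yau manifold its product is the Yukawa coupling of the quantum periods. We prove that birational projective manifolds with nef canonical class have isomorphic Hochschild cohomology algebras, in every dimension. The proof compares their chiral de Rham complexes on the loop space of a common affine open subset.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

The subject of this paper is the behaviour of quantum periods under birational maps.

Barannikov \cite{B} attached periods to the non-commutative deformations of a complex projective manifold $X$. The tangent space to these deformations is, up to a shift, the graded algebra
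\[
HT^{*}(X)=\bigoplus_{p,q}H^{q}(X,\Lambda^{p}T_{X})[-p-q].
\]
By a theorem stated by Kontsevich and proved in \cite{CV}, it is isomorphic to the Hochschild cohomology algebra $HH^{*}(X)$. When $X$ is Calabi--Yau, its structure constants are the Yukawa couplings of the quantum periods, and mirror symmetry should identify it with the quantum cohomology of a mirror partner. Mirror constructions, however, determine $X$ only up to birational equivalence. For the theory to be consistent, the algebra must not depend on the model. We prove this.

\begin{thm*}
Let $X$ and $Y$ be birational smooth complex projective varieties with nef canonical classes. Then $HT^{*}(X)\simeq HT^{*}(Y)$, and hence $HH^{*}(X)\simeq HH^{*}(Y)$, as graded algebras.
\end{thm*}

Birational Calabi--Yau manifolds have the same Betti and Hodge numbers, by Batyrev and Kontsevich (\cite{Ba}, \cite{DL}). McLean \cite{Mc} proved that they have the same small quantum cohomology, up to a change of Novikov rings. Our theorem is the statement on the other side of the mirror. It would follow from the conjecture of Bondal--Orlov and Kawamata (\cite{BO}, \cite{Ka}) that $X$ and $Y$ are derived equivalent. That conjecture is known for threefolds \cite{Br}, for various explicit flops, and for some classes of hyperk\"ahler manifolds (\cite{MSYZ}, \cite{DWZ}). It is open in general. For hyperk\"ahler manifolds the theorem also follows from \cite{Hu}. We make no assumption on the birational map.

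The proof uses several earlier ideas. Following Kapranov and Vasserot \cite{KV}, we view the chiral de Rham complex of \cite{MSV} as a space of currents on loops. Like McLean, we recover $X$ and $Y$ from a common affine open set $U$. The boundary divisors are put back by screening operators, as was done for toric varieties and their hypersurfaces by Borisov \cite{Bo}; see also \cite{MS}, \cite{FL}. Products come from collisions of points on a curve, as in \cite{BD}. The treatment of blow-ups is modelled on their treatment in quantum cohomology in \cite{I} and \cite{KKPY}. Finally, \S\ref{minimal} is an algebraic form of the physical principle that the B-model does not depend on K\"ahler parameters \cite{W}.

Here is the plan. In \S\ref{currents} we describe currents on the loop spaces of $U$. In \S\ref{screening} we use a finite set of divisorial valuations to define a differential and products on these currents. This involves no compactification of $U$. In \S\ref{models} each smooth projective compactification $V$ gives a completion of the resulting complex, and from it an algebra $B(V)$. In \S\ref{minimal} we show that $B(X)$ is $HT^{*}(X)$, with scalars extended, when $K_{X}$ is nef. In \S\ref{blowups} we show that a blow-up does not change certain finite-dimensional quotients of $B(V)$. In \S\ref{periods} we deduce the theorem from weak factorization and return to quantum periods.

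Signs follow the Koszul rule. We use the homological perturbation lemma freely: a contraction of a complex onto its cohomology, with homotopy $h$, persists under a change $\delta$ of the differential whenever $\sum_{j}(-h\delta)^{j}$ converges.

\section{Currents on loop spaces}\label{currents}

This section fixes the spaces on which all our operators act.

\subsection{Currents}
For a scheme $S$ of finite type over $\C$ with residue complex $K_{S}$, put
\[
\cF(S)=\operatorname{Hom}_{\cO_{S}}(\Omega^{*}_{S},K_{S})=\bigoplus_{\eta\in S}\cF_{\eta}(S).
\]
We call its elements \emph{currents} and write $\partial$ for the differential coming from $K_{S}$. The de Rham differential is not used. A functional $c$ on $a$-forms at a point of dimension $d$ has \emph{degree} $|c|=a-d$. For smooth $S$ this is the Cousin resolution of $\Omega^{*}_{S}$, with $H^{q}_{\eta}(\Omega^{p})$ in degree $q-p$. We use the following standard facts (\cite{Ha}, \cite{Y}).

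Currents have external products, direct images under finite maps, and inverse images under smooth maps. These operations commute with $\partial$ and satisfy base change. Forms act by multiplication and vector fields by contraction. The closure of a point $\eta$ has a fundamental class $[\eta]\in\cF_{\eta}$ of degree zero. It is killed by $\partial$ and by contraction with vector fields tangent to the closure. The component $\cF_{\eta}\to\cF_{\eta'}$ of $\partial$ is \'etale local. It depends only on the formal completion along any locally closed set containing $\eta$ and $\eta'$.

A scheme is \emph{placid} if it is a limit of schemes of finite type under smooth affine maps. Any two such presentations are cofinal through smooth maps (\cite{BKV}, \S1). For a union of placid schemes along finitely presented closed embeddings, define $\cF$ as the colimit under inverse images and direct images, as in \cite{KV}. All the facts above carry over. In particular, a vector field is determined at a finite level up to vertical fields, and these kill inverse images. A \emph{point} will mean the generic point of an irreducible finitely presented closed subset.

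\subsection{Loops in an affine variety}\label{loops}
Let $U$ be a smooth connected affine variety with an \'etale map $x:U\to\A^{n}$. For a ring $A$ and a point $(z_{i})\in A^{I}$, put $\Pi=\prod_{i\in I}(\zeta-z_{i})$ and let $A_{\Pi}$ be the $\Pi$-adic completion of $A[\zeta]$. Let $\cL_{I}\to\A^{I}$ classify the $z_{i}$ together with a loop $u\in U(A_{\Pi}[\Pi^{-1}])$. Its fibre at the origin is the usual loop space $\cL$, with $\cL(A)=U(A((\zeta)))$. For $\cL$ the following is in \cite{Dr}.

\begin{prop}\label{placid}
The subscheme of $\cL_{I}$ on which the poles have a given bound is placid. For large $r$ it is the base change of a scheme of finite type, unramified over the space of $x(u)\bmod\Pi^{r}$.
\end{prop}

\begin{proof}
Write $U=\{f(x,y)=0\}\subset\A^{n}\times\A^{m}$, where $f$ has $m$ components and $\partial f/\partial y$ is invertible on $U$. Let $G$ be a polynomial matrix inverse to it modulo $(f)$. Fix a bound for the poles of $x$ and $y$. Take $c$ large in terms of this bound, and $r\gg c$. Newton's iteration $y\mapsto y-Gf$ identifies the solutions of $f=0$ with the classes $y\bmod\Pi^{r}$ such that $f\equiv0\bmod\Pi^{r-c}$ and $Gf\equiv0\bmod\Pi^{r}$. These conditions involve only $x\bmod\Pi^{r+c}$. The resulting scheme is unramified because $x$ is \'etale.
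\end{proof}

We call this scheme of finite type \emph{level $r$}. Define $\dim\eta$ as the dimension of $\eta$ at level $r\gg0$, minus $nr|I|$. The following properties come directly from the definition.
\begin{itemize}
\item[(a)] Where two groups of points $z_{i}$ stay apart, $\cL_{I}$ is the product of their loop spaces.
\item[(b)] A nilpotent change of the $z_{i}$ does not change $A_{\Pi}[\Pi^{-1}]$. So the fields $\partial/\partial z_{i}$ lift to $\cL_{I}$, and on the formal neighbourhood of $z_{i}=z_{j}$ one can forget $z_{i}$. In particular the completion over the origin is $\cL\times\widehat{\A}^{I}$.
\item[(c)] The loops with no pole along $\zeta=z_{j}$ form a closed subspace, which is pro-smooth over $\cL_{I\setminus j}\times\A^{1}$. For $\A^{n}$ this map is a linear surjection, and $U$ is \'etale over $\A^{n}$.
\item[(d)] Translations and dilations of $\zeta$ act on everything.
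\end{itemize}

Let $\cF=\bigoplus_{w\in\Z}\cF_{w}\subset\cF(\cL)$ be the span of the eigenvectors of the dilations. We call $w$ the \emph{weight}; the coefficient of $\zeta^{k}$ in $x(u)$ has weight $k$. Let $Q$ be contraction with the vector field $\xi=du/d\zeta$. It raises degree and weight by one, and $Q^{2}=0$.

\subsection{Loops in a compactification}\label{formal}
A \emph{model} is a smooth projective $V\supset U$ with an ample divisor $H$ supported on $V\setminus U$. Let $\cE_{V}$ be the set of components of the divisor $V\setminus U$. A point $\eta$ of $\cL$ is an arc in $V$. It has a centre in $V$ and a vector of orders of contact $a(\eta)\in\Z_{\geq0}^{\cE_{V}}$.

Let $\cL^{V}_{I}$ be the space of formal loops of \cite{KV}. These are the nilpotent deformations, with poles allowed, of maps $\Spec A_{\Pi}\to V$. Consider the maps for which each $v\in\cE_{V}$ pulls back to a prescribed divisor $\sum_{i}a_{iv}(z_{i})$. They form a locally closed subset of $\cL^{V}_{I}$, and also of $\cL_{I}$. Indeed, in $\cL_{I}$ the condition says that the sections of finitely many very ample boundary divisors, multiplied by prescribed powers of the $\zeta-z_{i}$, are regular and generate the unit ideal. The two formal completions along this subset coincide, since both classify deformations of the same loops in $U$.

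Thus $\cF$ is also a space of currents on formal loops in $V$. This gives it a second differential $\partial_{V}$, and a grading by the codimension $q(\eta)$ in the arc space of $V$. Let $K$ be the divisor of $dx_{1}\wedge\dots\wedge dx_{n}$ on $V$. Comparing the lattice $u^{*}T_{V}$ with the coordinate lattice gives the first of the formulas
\begin{equation}\label{dim}
-\dim\eta=q(\eta)+K\cdot a(\eta),\qquad\sum_{v}a_{v}(\eta)\leq\mathrm{const}\cdot q(\eta).
\end{equation}
The second expresses the positivity of the log canonical threshold of $V\setminus U$ \cite{Mu}.

The complex $(\cF,\partial_{V})$ localizes on $V$ by the centres of arcs. It is the Cousin complex for the dilation-invariant closed subsets. It is therefore a flasque resolution \cite{Ke} of its part that is regular along the whole arc space. The main theorem of \cite{KV} identifies that sheaf, with the products given by collision of points, with the chiral de Rham complex $\Och_{V}$.

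In \'etale coordinates $t_{i}$ the sheaf $\Och_{V}$ has a basis over $\cO_{V}$ of monomials in
\[
t_{i,k},\ \beta_{i,k},\ \psi_{i,k}\quad(k\geq1),\qquad dt_{i,k}\quad(k\geq0).
\]
Here $k$ is the weight, and $\beta_{i,k}$ and $\psi_{i,k}$ are the derivative and the contraction along the coefficient of $\zeta^{-k}$ in $t_{i}$. Each $\Och_{V,w}$ has a finite filtration with coherent quotients \cite{MSV}. So $H^{q}(V,\Och_{V,w})$ is finite-dimensional, and it vanishes unless $w\geq0$ and $0\leq q\leq n$.

The operator $Q$ is the Koszul differential that sends $dt_{i,k}$ and $\beta_{i,k}$ to non-zero multiples of $t_{i,k+1}$ and $\psi_{i,k+1}$. Hence the inclusion
\begin{equation}\label{PV}
\Lambda^{*}T_{V}=\cO_{V}[\psi_{i,1}]\subset(\Och_{V},Q)
\end{equation}
is a quasi-isomorphism (cf.\ \cite{Bo}). On $\Lambda^{*}T_{V}$ the normally ordered product is the wedge product. We shall also use the grading
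\begin{equation}\label{L}
L(c)=w+q-|c|.
\end{equation}
Both $\partial_{V}$ and $Q$ preserve it. On $\Och_{V}$ it is non-negative, and its zero part is $\Lambda^{*}T_{V}$.

\section{Screening}\label{screening}

Fix a finite set $\cE$ of divisorial valuations of $\C(U)$ having no centre on $U$. For $v\in\cE$ let $\eta_{v}\in\cL$ be the generic arc transversal to the divisor $v$. Introduce variables $g_{v}$ and put
\[
\Phi=\sum_{v\in\cE}g_{v}[\eta_{v}].
\]

\subsection{The differential and the products}
For $c\in\cF$ let $c(z)$ be the current on the one-point loop space over $\A^{1}$ obtained by translating $c$ to a variable point $z$. A current written without an argument stays at $0$. By (a), we can form external products at distinct points. For such a product $b$, let $\Res b\in\cF$ be the direct image, under $\cL\times\widehat{\A}^{I}\to\cL$, of the part of $\partial b$ lying over the origin. Put
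\begin{align}
Dc&=\sum_{k\geq0}\frac{1}{k!}\Res\bigl(c\boxtimes\Phi(z_{1})\boxtimes\dots\boxtimes\Phi(z_{k})\bigr),\label{D}\\
b_{(j)}c&=\sum_{k\geq0}\frac{1}{k!}\Res\bigl(z^{j}dz\wedge b(z)\boxtimes c\boxtimes\Phi(z_{1})\boxtimes\dots\boxtimes\Phi(z_{k})\bigr).\label{prod}
\end{align}
We call $z_{1},\dots,z_{k}$ \emph{screening points} and the others \emph{marked points}. Write $bc=b_{(-1)}c$, and let $\one$ be the fundamental class of the space of arcs in $U$. Both $D$ and the product $bc$ preserve weights.

\begin{prop}\label{identities}
The following hold for power series in the $g_{v}$.
\begin{itemize}
\item[(1)] $D^{2}=0$, and $D$ is a derivation of all the products. It kills fundamental classes.
\item[(2)] The vacuum axioms of a vertex algebra hold for $\one$. The Borcherds identity holds up to a homotopy.
\item[(3)] $Q$ anticommutes with $D$ and is a derivation of all the products.
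\item[(4)] Let $\theta=\sum_{v}\ell_{v}g_{v}\partial/\partial g_{v}$ with $\ell_{v}\in\Z$. There is an operator $\Gamma$ of degree $0$ and weight $-1$ such that $\nabla=\theta+\Gamma$ commutes with $D+Q$ and is a derivation of $bc$ up to a homotopy for $D+Q$.
\end{itemize}
The homotopies and $\Gamma$ are sums of the same kind as \eqref{prod}. Every term of $\Gamma$ contains a screening point.
\end{prop}

\begin{proof}
Consider a product of currents at marked and screening points, multiplied by a rational form in the marked points with poles only where they collide. By (a) and the Leibniz rule, its boundary is a sum of terms in each of which one group of points has come together. A group may consist of a single point.

A group without a marked point contributes nothing, because a product of $\Phi$'s is a combination of fundamental classes. For the other groups use (b) to forget all their points but one. This direct image commutes with $\partial$. By translation invariance, it replaces the group by the corresponding operation, placed at the remaining point. Now take the part over the origin of the identity $\partial^{2}=0$.

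With one marked point this gives $D^{2}=0$, and with two it gives the Leibniz rule. With three, the groups containing exactly two marked points give the three terms of the Borcherds identity in residue form. The other groups give the commutator of $D$ with a ternary operation. Also $D[\eta]=0$, since all factors in \eqref{D} are then fundamental classes.

By (c), inserting $\one$ is a smooth inverse image. So in \eqref{prod} with $b=\one$ or $c=\one$, a boundary over the origin can come only from the pole of $z^{j}$, and only for $k=0$. This gives $\one_{(j)}c=\delta_{j,-1}c$, and $b_{(j)}\one=\delta_{j,-1}b$ for $j\geq-1$.

For (3), let $\iota$ be contraction with $\xi-\sum\partial/\partial z_{i}$, summed over the screening points. On a screening factor this field is the infinitesimal translation, so $\iota$ kills $\Phi(z_{i})$. On a marked factor $\iota$ acts as $Q$, and $\Res$ carries it to $Q$.

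For (4), let $\varepsilon$ be an odd parameter and replace $\Phi(z)$ by $\Phi(z)\pm\varepsilon\,dz\wedge\theta\Phi(z)$. Choose the sign so that $\iota+\varepsilon\theta$ kills this current. Products of these currents are still $\partial$-closed, so the preceding arguments apply. Write the new differential as $D+\varepsilon\Gamma$. Then $D+Q+\varepsilon(\theta+\Gamma)$ has square zero and is a derivation of the new product. The coefficient of $\varepsilon$ in these two identities is (4).
\end{proof}

\subsection{Leading terms}\label{leading}
Let $V$ be a model with $\cE_{V}\subset\cE$. Regard a curve class $\beta$ as the vector $(v\cdot\beta)_{v\in\cE_{V}}\in\Z^{\cE}$. For $v\notin\cE_{V}$ put $y_{v}=e_{v}-a(\eta_{v})$, where $e_{v}$ is the basis vector. Let $P_{V}$ be the monoid generated by the effective classes and the $y_{v}$. Define a linear form by $\ell(\beta)=H\cdot\beta$ and $\ell(y_{v})=1$. It is positive on $P_{V}\setminus0$ and takes each value there finitely often.

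In the \emph{frame of $V$} we identify a current $c$ at $\eta$ with $g^{a(\eta)}c$. Grade the variables by $q(g_{v})=1+\dim\eta_{v}$, and a current at $\eta$ by $-\dim\eta$. By \eqref{dim}, $g^{a(\eta)}c$ then has grade $q(\eta)$, and
\begin{equation}\label{q}
q(g^{\beta})=-K_{V}\cdot\beta,\qquad q(g^{y_{v}})=1-q(\eta_{v})<0.
\end{equation}
Each moving point adds one to the dimension and $\Res$ subtracts one. So all our operations are homogeneous for $q$. In particular $D$ raises it by one and the products preserve it.

\begin{prop}\label{frame}
In the frame of $V$ the operations of Proposition \ref{identities} have the following properties.
\begin{itemize}
\item[(1)] They involve only monomials $g^{m}$ with $m\in P_{V}$. On given arguments, the coefficient of each monomial is a finite sum.
\item[(2)] Put $g^{\beta}=0$ for all $\beta\neq0$. Then $D$ and the products are given by \eqref{D} and \eqref{prod} on the formal loop spaces $\cL^{V}_{I}$, with $\Phi$ replaced by $\sum_{v\notin\cE_{V}}g^{y_{v}}[\eta_{v}]$.
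\end{itemize}
In particular the constant term of $D$ is $\partial_{V}$, and the constant terms of the products extend those of $\Och_{V}$.
\end{prop}

\begin{proof}
(1) Let a product of points $\eta_{i}$ specialize to $\eta'$ over the origin. Realize the specialization over a complete discrete valuation ring $A$. The loop is a rational map from the regular surface $\Spec A[[\zeta]]$ to $V$, defined away from the closed point. Resolve it, and intersect the pull-back of each boundary divisor with the two fibres. This gives
\[
\sum_{i}a(\eta_{i})=a(\eta')+\beta,
\]
where $\beta$ is the class of the exceptional part of the special fibre. The monomial of this term has exponent $\beta+\sum y_{v}$, summed over the screening points labelled by $v\notin\cE_{V}$. The monomial determines $\beta$, the number of those points, and $q(\eta')$. By \eqref{dim} it then bounds $a(\eta')$, and hence the number of the other screening points.

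(2) As $H$ is ample, $\beta=0$ exactly when the map is regular. By \S\ref{formal}, such terms can be computed on formal loops in $V$. Let $I$ index the marked points and the screening points labelled outside $\cE_{V}$. Let $b$ be the product of their currents, at a point $\eta=(\eta_{i})$. Let $\eta'$ be a point over the origin, of codimension one in the closure of $\eta$ in $\cL^{V}_{I}$. A term with $\beta=0$ that lands at $\eta'$ has exactly
\[
k_{v}=a_{v}(\eta')-\sum_{i}a_{v}(\eta_{i})
\]
further screening points labelled $v\in\cE_{V}$. We must show that one such term equals $\prod k_{v}!$ times the component of $\partial b$ at $\eta'$.

Take \'etale coordinates $t$ at the centre of $\eta'$. Our currents are supported on loops having poles only along $\Pi_{I}=0$, of some order $M$. At a high level $r$, represent $\Pi_{I}^{M}t(u)$ by a polynomial of degree less than $(M+r)|I|+rk$, where $k=\sum k_{v}$. If $|I|$ divides $r$, these polynomials also form a finite level for the set $I$ alone. In these coordinates, forgetting the $k$ further points is a projection along $\A^{k}$.

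Pass to the henselization at $\eta'$. Pull back an equation of $v$ by $u$ and remove its known zeros at the $z_{i}$, $i\in I$. The result has a Weierstrass polynomial of degree $k_{v}$. At $\eta$ the roots of these polynomials are simple and distinct, since for large $r$ the map $u$ is generic away from the $z_{i}$. The support of the product current is the space of orderings of these roots. It is finite of degree $\prod k_{v}!$ over the closure of $\eta$. At its generic points the current is the \'etale inverse image of $b$. Its direct image is therefore $\prod k_{v}!\cdot b$, and direct image commutes with $\partial$.

It remains to compare this projection with the one given by (b). The boundary current comes from a fixed level and is killed by a fixed power of the ideal of the origin. Modulo that power the two projections agree on all Laurent coefficients up to any prescribed order, once $r$ is large. So they give the same direct image.
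\end{proof}

\section{The algebra of a model}\label{models}

Let $\Lambda_{V}$ be the span of the $q$-homogeneous series $\sum_{m\in P_{V}}\lambda_{m}g^{m}$ with $\lambda_{m}\in\C$. It is a domain. Let $C_{V,w}$ be the span of the series $\sum_{m\in P_{V}}g^{m}c_{m}$, with $c_{m}\in\cF_{w}$ taken in the frame of $V$, that are homogeneous for $q$ and for the degree. By Proposition \ref{frame}, all our operations act on $C_{V}=\bigoplus_{w}C_{V,w}$. The perturbation lemma contracts $(C_{V,w},D)$ onto a finite free complex
\begin{equation}\label{finite}
H^{*}(V,\Och_{V,w})\otimes\Lambda_{V}.
\end{equation}

Let $\Bbbk\supset\Lambda_{V}$ be an algebraically closed field and put $\bV(V)=H(C_{V},D)\otimes\Bbbk$. By Proposition \ref{identities} this is a vertex superalgebra. (In the Borcherds identity, the terms passing through negative weights are exact by the contraction, which is continuous.) Its weight spaces are finite-dimensional and vanish for $w<0$.

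\begin{prop}\label{blocks}
Let $\bV$ be a vertex superalgebra with such a grading. Then $\bV_{0}$ is a supercommutative associative algebra. For an idempotent $e\in\bV_{0}$, the field $Y(e,z)$ is a constant projector commuting with all fields. For even $a\in\bV_{0}$ with spectral idempotents $e_{\lambda}$, the generalized eigenspaces of $a_{(-1)}$ are the $e_{\lambda}\bV$.
\end{prop}

\begin{proof}
For $a,b\in\bV_{0}$ we have $a_{(j)}b=0$ when $j\geq0$. So their fields commute and $Y(ab,z)=Y(a,z)Y(b,z)$. Differentiating $Y(e,z)^{2}=Y(e,z)$ shows that $Y(e,z)$ is constant, and locality makes it central. Suppose $a^{N}=0$. Then $a_{(-1)}^{N}$ is a sum of products of commuting modes, each containing a mode that lowers the weight. Hence $a_{(-1)}$ is nilpotent in each weight. Apply this to $(a-\lambda)e_{\lambda}$.
\end{proof}

\begin{defn*}
Let $B(V)$ be the cohomology of $D+Q$ on $\prod_{w\geq0}(C_{V,w}\otimes\Bbbk)$, the product being taken in each degree. It carries the multiplication $bc$ and the decreasing filtration $F$ by weight. Let $\mathfrak{m}\subset B(V)$ be the inverse image of the ideal of $\bV_{0}(V)$ generated by the classes $[\eta_{v}]$, $v\in\cE$. Let $B_{N}(V)$ be the quotient of $B(V)/F^{N}$ by the two-sided ideal generated by all products $x_{1}(x_{2}(\cdots x_{N}))$ with $x_{i}\in\mathfrak{m}$.
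\end{defn*}

We shall not need $B(V)$ to be associative. The weight filtration gives a multiplicative spectral sequence with $E_{1}=\bV(V)$. Since $E_{1}$ is finite-dimensional in each weight, $B(V)$ is complete and its associated graded space is $E_{\infty}$. The graded algebras $B_{N}(V)$ are finite-dimensional, and their formation commutes with extension of $\Bbbk$.

\section{Minimal models}\label{minimal}

Here we show that, when the canonical class is nef, the variables $g_{v}$ have no effect on the algebra.

\begin{thm}\label{nef}
Let $X$ be a model with $K_{X}$ nef, and let $\Bbbk$ contain $\widehat{\Lambda}=\C[[P_{X}]]$. For large $N$ there are isomorphisms of graded algebras
\[
B_{N}(X)\simeq B(X)\simeq HT^{*}(X)\otimes\Bbbk.
\]
\end{thm}

\begin{proof}
Allow all series over $P_{X}$, not only the $q$-homogeneous ones. This only extends scalars in \eqref{finite}. Let $\mathcal{T}$ be the resulting total complex over $\widehat{\Lambda}$, consisting of sums over weights that are bounded below. Negative weights are contractible; we admit them so that $\nabla$ acts on $\mathcal{T}$.

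\emph{Step 1: reduction to a finite complex.} Perturbing by $Q$, we contract $\mathcal{T}$ onto $\prod_{w}H^{*}(X,\Och_{X,w})\otimes\widehat{\Lambda}$. Since $K_{X}$ is nef, \eqref{q} gives $q(g^{m})\leq0$ on $P_{X}$. So every term of $D$ raises the codimension by at least one. Hence the differential does not lower the grading $L$ of \eqref{L}, where we give the monomials $L=0$. In a fixed degree $L$ and $w$ differ by a bounded amount, so the filtration by $L$ is complete.

Each graded piece is a finite free complex over the local ring $\widehat{\Lambda}$. Its reduction modulo the maximal ideal computes the corresponding part of the hypercohomology of $(\Och_{X},Q)$. By \eqref{PV}, the pieces with $L>0$ are contractible. They remain so after tensoring with $\Bbbk$. Therefore $B(X)=H(\mathcal{T})\otimes\Bbbk$, and $\mathcal{T}$ contracts onto a complex
\[
M=(HT^{*}(X)\otimes\widehat{\Lambda},\delta),
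\]
where $\delta$ has no constant term. The constant term of the product is local on $X$ and extends the wedge product. So it induces the usual product on $HT^{*}(X)$.

\emph{Step 2: the residue of the connection.} Take $\theta(g^{m})=\ell(m)g^{m}$, with $\ell$ as in \S\ref{leading}. Transferring $\nabla$ to $M$ gives an operator
\[
\theta+R+(\text{terms with }\ell>0)
\]
that commutes with $\delta$. We claim that $R$ is nilpotent.

The endomorphism $R$ is induced by the constant term $\nabla_{0}$ of $\nabla$ in the frame of $X$. This is multiplication by $\ell(a(\eta))$ plus the constant term of $\Gamma$, and it is local on $X$. Both summands take values in currents centred in $X\setminus U$; for $\Gamma$ this is because each term contains a screening point. On an affine open set $X'$ the cohomology of $\partial_{X}+Q$ is $H^{0}(X',\Lambda^{*}T)$, which injects into $H^{0}(X'\cap U,\Lambda^{*}T)$. So $\nabla_{0}$ acts on it by zero. The Mayer--Vietoris sequences for a finite affine cover prove the claim.

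\emph{Step 3: constancy.} The lowest term $\delta_{j}$ of $\delta$, of order $\ell=j>0$, satisfies $(j+\operatorname{ad}R)\delta_{j}=0$. Hence $\delta=0$. Since all the operators $j+\operatorname{ad}R$ with $j>0$ are invertible, a change of basis with constant term $1$ brings the connection to the form $\theta+R$. The product $\mu$ on $M=H(\mathcal{T})$ is horizontal by Proposition \ref{identities}(4). Its term of order $j$ thus satisfies $(j+R)\mu_{j}=0$, where $R$ acts nilpotently on bilinear maps. So $\mu_{j}=0$ for $j>0$. Everything here preserves degrees, and we obtain $B(X)\simeq HT^{*}(X)\otimes\Bbbk$.

Finally, in the frame of $X$ the class $[\eta_{v}]$ has $q\geq1$, while \eqref{finite} has $q\leq n$. So these classes are nilpotent in $\bV_{0}(X)$, and $\mathfrak{m}$ is a proper graded ideal. As $HT^{0}(X)=\C$, it is nilpotent. Also $F^{N}B(X)=0$ for large $N$, since $B(X)$ is finite-dimensional.
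\end{proof}

\section{Blow-ups}\label{blowups}

Let $V'\to V$ be the blow-up of a model along a smooth connected $Z\subset V\setminus U$ of codimension $r\geq2$. Let $E$ be the exceptional divisor, and assume $\cE_{V'}\subset\cE$. We shall compare $B(V')$ with $B(V)$.

\subsection{Two completions}
Put $s=g^{y_{E}}$, and let $\varphi$ be $[\eta_{E}]$ in the frame of $V$. It is the fundamental class of the arcs through $Z$. We have $q(\varphi)=r$ and $q(s)=1-r$. The frames of $V'$ and $V$ differ by the factor $s^{\ord_{Z}\eta}$. A line in a fibre of $E$ has monomial $s^{-1}$, and $P_{V'}\subset P_{V}+\Z y_{E}$.

Write $P_{V}=\overline{P}\oplus\Z_{\geq0}y_{E}$. Let $\Lambda$ be the span of the homogeneous scalar series over $\overline{P}\oplus\Z y_{E}$. It is a domain containing both $\Lambda_{V}$ and $\Lambda_{V'}$. Let $\widehat{C}$ be the span of the homogeneous series with coefficients in $\cF$. Let $C\subset\widehat{C}$ consist of those in which each element of $\overline{P}$ occurs with finitely many powers of $s$.

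\begin{prop}\label{two}
Our operations act on $\widehat{C}$ and preserve $C$. In each weight the maps
\[
C_{V'}\otimes_{\Lambda_{V'}}\Lambda\to C,\qquad C_{V}\otimes_{\Lambda_{V}}\Lambda\to\widehat{C}
\]
are homotopy equivalences for $D$.
\end{prop}

\begin{proof}
In the frame of $V$, each term of $D-\partial_{V}$ raises the order in $\overline{P}$ or the power of $s$. So the operations and the perturbation series converge on $\widehat{C}$.

Now use the frame of $V'$. Among the monomials of $P_{V'}$ over a given element of $\overline{P}$, the power of $s$ is bounded above, because $\ell\geq0$ on $P_{V'}$ and $\ell(y_{E})<0$ for the form $\ell$ of $V'$. In an operation on given arguments it is also bounded below, by homogeneity and because codimensions are non-negative. So $C$ is preserved. A term of $D-\partial_{V'}$ either raises the order in $\overline{P}$, or has monomial $s^{-j}$ with $j\geq1$. In the second case it does not raise the codimension in the arcs of $V'$, while the contracting homotopy lowers it. So the perturbation series converges on $C$.

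In both cases the result is the complex \eqref{finite} with scalars extended.
\end{proof}

\subsection{The difference of the completions}
Let $C^{0}\subset\widehat{C}^{0}$ be the complexes obtained by putting the non-zero elements of $\overline{P}$ equal to zero. For fixed weight, degree and $q$, the first is a direct sum over the powers of $s$ and the second is the direct product. We call the quotient of such a product by the sum its \emph{tail}.

\begin{prop}\label{tail}
The operator $\varphi_{(-1)}$ is a quasi-isomorphism of $\widehat{C}^{0}/C^{0}$ in each weight.
\end{prop}

\begin{proof}
We shall use the following observation. If a differential does not involve $s$, and has cohomology in only finitely many codimensions, then its tail is acyclic.

\emph{Step 1: coordinates.} By Proposition \ref{frame}(2) both complexes are local on $V$. Away from $Z$ the tail is acyclic. By Mayer--Vietoris we may therefore assume that $V$ is affine, with \'etale coordinates such that $Z=\{t_{1}=\dots=t_{r}=0\}$. The proof of Proposition \ref{frame}(2) is local, and we apply it to $U'=\{t_{1}\cdots t_{r}\neq0\}$. It identifies our differential with \eqref{D} for loops in $U'$, where
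\[
\Phi=[S_{e_{1}}]+\dots+[S_{e_{r}}]+s[S_{(1,\dots,1)}].
\]
Here $S_{a}$ denotes the set of arcs in $V$ with $\ord t_{i}=a_{i}$ for $i\leq r$.

Let $\cS_{a}$ be the space of $\partial$-closed currents at the generic points of $S_{a}$, and put $\cS=\bigoplus_{a}\cS_{a}$. The closure of a product of strata at $k$ moving points and at $0$ is smooth over $\A^{k}$. Its fibre over the origin has codimension $k$. So $\cS$ is stable under $D$ and $\varphi_{(-1)}$, and only the terms with one moving point contribute.

Since $S_{a}$ is affine and pro-smooth, $\cS_{a}$ is the only cohomology of the currents supported on $S_{a}$. Only finitely many strata occur in each codimension. So $\cS\subset\cF$ is a quasi-isomorphism both for $\partial_{V}$ and for $\partial_{V'}$. The filtrations used in Proposition \ref{two} now show that we may replace $\cF$ by $\cS$ in both $\widehat{C}^{0}$ and $C^{0}$.

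Let $\cS^{\geq j}$ be the subcomplex with $\min a_{i}\geq j$. On $\cS^{\geq j}/\cS^{\geq j+1}$ the differential does not involve $s$. It computes local cohomology along $\{\ord_{Z}=j\}$, which is smooth and covered by $r$ affine sets, so the cohomology is bounded. Thus the inclusions between the tails of the $\cS^{\geq j}$ are quasi-isomorphisms. For $j\geq1$ all arcs are centred on $Z$. By \'etale locality we may then assume $V=\A^{r}\times Z$ and $U'=\mathbb{G}_{m}^{r}\times Z$.

\emph{Step 2: commuting fields.} Now $S_{a}$ and $\cS_{a}$ make sense for all $a\in\Z^{r}$. Let $X^{b}(z)$ be the field of $[S_{b}]$. Multiplying the coordinates by $(\zeta-z)^{b}$ is an automorphism of the two-point loop space, and it turns $\one(z)$ into $[S_{b}](z)$. Therefore
\[
X^{b}(z)=\tau_{\infty}(z)^{b}\,\tau_{0}(z)^{-b},
\]
where $\tau_{\infty}(z)$ and $\tau_{0}(z)$ are the translations by $\zeta-z$, with powers expanded in $z/\zeta$ and in $\zeta/z$ respectively. These are the lattice vertex operators of \cite{Bo}. They commute with each other and satisfy $X^{b}X^{b'}=X^{b+b'}$. They commute with $D$ by Proposition \ref{identities}(1). They also commute with the fields $\omega_{i}(z)$ of multiplication by the invariant forms $dt_{i}(z)/t_{i}(z)$. Put $X=X^{(1,\dots,1)}$; its constant term is $\varphi_{(-1)}$.

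The one-form $\oint\zeta^{j}\omega_{i}(\zeta)\,d\zeta$, taken around both points, is regular on the two-point loop space. So multiplication by it commutes with $\Res$. For $z\neq0$ it is the sum of a contribution at $0$ and a contribution at $z$. The latter restricts on $S_{b}(z)$ to $-b_{i}z^{j}dz$. Hence
\begin{equation}\label{relation}
[D,\omega_{i}(z)]=\pm\bigl(X^{e_{i}}(z)+sX(z)\bigr).
\end{equation}

\emph{Step 3: the inverse.} Write $\sim$ for equality up to a commutator with $D$. Since our fields commute, we can multiply the relations \eqref{relation}. We get $X\sim(-s)^{r}X^{r}$, and so
\[
1\sim(-s)^{r}X(z)^{r-1}.
\]
Differentiating and multiplying by $X^{2-r}$ gives $\partial_{z}X(z)\sim0$. Integrating the homotopy mode by mode gives $X(z)\sim\varphi_{(-1)}$, where the homotopy is still a field commuting with all the $X^{b}$. Multiply by $X^{-1}(z)$ and take the constant term:
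\[
1\sim\varphi_{(-1)}\,(X^{-1})_{(-1)}.
\]
These two operators and the homotopy shift $a$ by vectors from a fixed finite set. So they map the tail of $\cS^{\geq j}$ to the tail of $\cS^{\geq1}$ for large $j$. By Step 1, $\varphi_{(-1)}$ is invertible on the cohomology of the tail.
\end{proof}

\subsection{Comparison of the algebras}

\begin{thm}\label{blow}
Let $\Bbbk$ contain $\Lambda$. Then $B_{N}(V')\simeq B_{N}(V)$ as graded algebras, for every $N$.
\end{thm}

\begin{proof}
By Proposition \ref{two}, the inclusion $C\subset\widehat{C}$ induces homomorphisms $\bV(V')\to\bV(V)$ and $B(V')\to B(V)$.

Let $\chi(t)$ be $t$ times the characteristic polynomial of $\varphi_{(-1)}$, transferred to $H^{*}(V,\Och_{V,0})\otimes\Lambda$. Modulo the non-zero elements of $\overline{P}$ this operator raises the codimension, so $\chi$ reduces to a power of $t$. The complex $\widehat{C}/C$ is complete for the order in $\overline{P}$. By Proposition \ref{tail}, $\chi(\varphi_{(-1)})$ is therefore invertible on its cohomology. On the other hand it vanishes on $\bV_{0}(V)$, so it is nilpotent in each weight of $\bV(V)$ by Proposition \ref{blocks}. The long exact sequence thus reduces to
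\[
0\to e\bV(V')\to\bV(V')\to\bV(V)\to0,
\]
where $e$ is the sum of the spectral idempotents of $\varphi$ with $\chi(\lambda)\neq0$. As $\chi(0)=0$, the element $e$ lies in the ideal of $\bV_{0}(V')$ generated by $\varphi$.

The differentials of the spectral sequence are derivations, and multiplication by $e$ on either side is the same projector. From $d_{j}e=2e\,d_{j}e$ we get $d_{j}e=0$ on every page. So the spectral sequence of $V'$ is the direct sum of its $e$-part and the spectral sequence of $V$. By completeness, $B(V')\to B(V)$ is surjective on each step of the filtration, and its kernel $J$ has associated graded space $eE_{\infty}$.

Lift $e$ to $b\in B(V')$. Then $b\in\mathfrak{m}$ and $J\subset\mathfrak{m}$. Multiplication by $b$ induces the identity on $eE_{\infty}$, so $J=bJ$. Hence $J$ maps to zero in $B_{N}(V')$. Finally, the ideal $\mathfrak{m}$ of $B(V')$ is the inverse image of the ideal $\mathfrak{m}$ of $B(V)$. The theorem follows.
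\end{proof}

\section{Birational invariance and quantum periods}\label{periods}

\subsection{Proof of the main theorem}
Let $X$ and $Y$ be birational projective manifolds with nef canonical classes. By the weak factorization theorem \cite{AKMW} there are projective manifolds
\[
X=V_{0},\ V_{1},\ \dots,\ V_{m}=Y
\]
such that in each adjacent pair one is the blow-up of the other along a smooth connected centre. Choose a common affine open set $U$ disjoint from the centres. Shrink it so that it has \'etale coordinates and every $V_{i}$ is a model. Put $\cE=\bigcup_{i}\cE_{V_{i}}$.

By Theorem \ref{blow}, the algebras $B_{N}(V_{i})$ and $B_{N}(V_{i+1})$ become isomorphic after extending scalars. We can amalgamate these extensions one after another, and all of them fix $\C$. For large $N$, Theorem \ref{nef} then gives an isomorphism of graded algebras
\[
HT^{*}(X)\otimes_{\C}\Bbbk\simeq HT^{*}(Y)\otimes_{\C}\Bbbk
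\]
over some field $\Bbbk$. The graded isomorphisms $HT^{*}(X)\to HT^{*}(Y)$ form a scheme of finite type over $\C$. It is non-empty, so it has a complex point. \qed

\subsection{Yukawa couplings in higher dimensions}
Suppose that $K_{X}$ is trivial. The normalized quantum periods of \cite{B}, \S6, satisfy
\[
\frac{\partial^{2}\Psi}{\partial t^{a}\partial t^{b}}=\hbar^{-1}\sum_{c}A_{ab}^{c}(t)\frac{\partial\Psi}{\partial t^{c}}.
\]
The symbol of the Gauss--Manin connection is contraction with polyvector fields. So the $A_{ab}^{c}(0)$ are the structure constants of $HT^{*}(X)$.

\begin{cor}
Birational projective manifolds with trivial canonical class have the same Yukawa couplings $A_{ab}^{c}(0)$, up to a graded linear change of coordinates. The indices run over all directions of the extended moduli space, the non-commutative ones included.
\end{cor}

In particular, the algebra that mirror symmetry predicts for the small quantum cohomology of the mirror partner does not depend on the birational model used to compute it.

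\begin{rem}
The isomorphism is not canonical, and we have shown only that it respects the total degree $p+q$. We have not compared the higher Taylor coefficients of $A_{ab}^{c}(t)$, that is, the full Frobenius manifolds of \cite{BK}.
\end{rem}

\end{document}
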